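\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator*{\esssup}{ess\,sup}
\title{Partial Regularity and Blowup for Reversible Mass-Action Reaction-Diffusion Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a negative answer to the global regularity question for reaction-diffusion systems with reversible mass-action kinetics, and we bound the size of their singular sets. First, if the nonlinearity dissipates entropy and has growth of order $p>1$, then every renormalized solution in dimension $n$ is locally bounded outside a closed set of parabolic Hausdorff dimension at most $n-2/(p-1)$. Second, for each $n\geq2$ we construct a network of reversible trimolecular reactions, with detailed balance and conservation of mass, that blows up in finite time from smooth positive data in every smooth bounded domain. For $n=1$, reactions of order four suffice. Both orders are the smallest possible.
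\end{abstract}

\section{Introduction}

Let $u=(u_1,\dots,u_m)$ be the concentrations of $m$ chemical species that react and diffuse in a smooth bounded domain $\Omega\subset\mathbb{R}^n$. If no matter crosses the boundary, then $u$ solves
\begin{equation}\label{RD}
\begin{gathered}
\partial_tu_i-d_i\Delta u_i=f_i(u),\\
\partial_{\mathbf n}u_i=0\ \text{ on }\partial\Omega,\qquad u(t=0)=u_0\geq0,
\end{gathered}
\end{equation}
with constant diffusivities $d_i>0$. A reversible reaction $\sum\alpha_iX_i\rightleftharpoons\sum\beta_iX_i$ is specified by two multi-indices $\alpha,\beta$. Finitely many such reactions, obeying the law of mass action and in detailed balance at a state $\bar u\in(0,\infty)^m$, give the nonlinearity
\begin{equation}\label{MA}
f(u)=\sum_rk_r\Big(\frac{u^{\alpha_r}}{\bar u^{\alpha_r}}-\frac{u^{\beta_r}}{\bar u^{\beta_r}}\Big)(\beta_r-\alpha_r),\qquad k_r>0.
\end{equation}
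We call this a \emph{reversible network}. Its \emph{order} is the largest number of molecules on one side of a reaction. It is \emph{conservative} if the two sides of each reaction have equally many molecules, so that $\sum_if_i=0$. Since the logarithm is increasing, every reversible network satisfies
\begin{equation}\label{ENT}
\sum_if_i(u)\log(u_i/\bar u_i)\leq0\qquad\text{for }u\in(0,\infty)^m.
\end{equation}
Hence the entropy $\int_\Omega H(u)\,dx$ does not increase, where
$$H(u)=\sum_ih_i(u_i),\qquad h_i(s)=s\log(s/\bar u_i)-s+\bar u_i.$$
When all the $d_i$ are equal, the maximum principle applied to $H(u)$ bounds the solution for all time. Whether classical solutions of (\ref{RD}), (\ref{MA}) are global for unequal diffusivities is a long-standing question; see the survey \cite{P} and the discussions in \cite{F1,F2}.

We first recall the positive results. Goudon and Vasseur \cite{GV} and Tang \cite{Tg} proved global regularity under the entropy condition for cubic growth when $n=1$ and quadratic growth when $n=2$. Quadratic systems with control of mass are globally regular in every dimension, by work of Kanel' \cite{K}, Caputo, Goudon, and Vasseur \cite{CGV}, Souplet \cite{S}, and Fellner, Morgan, and Tang \cite{FMT}. Higher orders can be treated when the diffusivities are close enough to one another \cite{CDF}. For arbitrary order and diffusivities, Fischer constructed global renormalized solutions \cite{F1} and proved weak-strong uniqueness \cite{F2}. A bound on the dimension of the singular set was obtained in \cite{GV} for quadratic systems. We know of no such bound for arbitrary order.

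In the opposite direction, Pierre and Schmitt \cite{PS1,PS2} constructed systems that preserve positivity, dissipate mass, and nevertheless blow up. Their examples are the closest to ours, but their nonlinearities are not of the form (\ref{MA}). To our knowledge it has remained open whether reversibility and the entropy law rule out blowup.

Our strategy comes from Coiculescu's paper \cite{C} on equations of Navier-Stokes type. That paper isolates a class of nonlinearities by an energy identity and soft analytic bounds. It proves partial regularity for the whole class, following Katz and Pavlovi\'c \cite{KP} and O\.za\'nski \cite{O}, by counting the cubes on which the dissipation exceeds a slightly subcritical threshold. It then shows that the class contains one of Tao's operators \cite{T}, which are assembled from elementary gates, each respecting the energy identity, so as to carry out a prescribed cascade. We run the same program with entropy in place of energy. In \cite{C,T} the outcome is an artificial equation. Here the gates can be chosen to be reversible chemical reactions, so the outcome is a counterexample to the original question.

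\begin{theorem}\label{MAIN}
Let $p$ be an integer, with $p\geq3$ if $n\geq2$ and $p\geq4$ if $n=1$. There is a constant $K_n>0$, depending only on $n$, with the following property. Whenever $d_1>0$ and $d_2\geq(1+K_n/p)d_1$, there is a conservative reversible network of order $p$, each of whose species has diffusivity $d_1$ or $d_2$, such that:
\begin{enumerate}
\item The equations $\partial_tu_i-d_i\Delta u_i=f_i(u)$ have a smooth self-similar solution on $(\mathbb{R}^n\times\mathbb{R})\setminus\{(0,0)\}$ whose components are all comparable to $(|t|+|x|^2)^{-1/(p-1)}$.
\item For every smooth bounded domain $\Omega$ and every $x_0\in\Omega$, there is a smooth positive $u_0$ for which the classical solution of (\ref{RD}) blows up at a finite time $T$. The only blowup point is $x_0$, and every $u_i(x_0,t)$ is comparable to $(T-t)^{-1/(p-1)}$.
\end{enumerate}
\end{theorem}

Partial regularity uses much less than the form (\ref{MA}). Throughout, $|u|=\max_i|u_i|$ for $u\in\mathbb{R}^m$.

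\begin{definition}
A locally Lipschitz map $f:[0,\infty)^m\to\mathbb{R}^m$ is \textbf{admissible of order $p>1$} if:
\begin{enumerate}
\item $f_i(u)\geq0$ whenever $u_i=0$;
\item the inequality (\ref{ENT}) holds for some $\bar u\in(0,\infty)^m$;
\item $|f(u)|\leq C(1+|u|)^p$.
\end{enumerate}
\end{definition}

For admissible $f$ and data of finite entropy, a global renormalized solution exists by \cite{F1}. The definition is recalled in Section 2.1. The singular set $S$ of such a solution consists of the points of $\overline\Omega\times(0,\infty)$ that have no neighborhood on which $u$ is essentially bounded. It is relatively closed.

\begin{theorem}\label{PR}
Let $n\geq1$, let $f$ be admissible of order $p$, and let $u$ be any renormalized solution of (\ref{RD}). Then $S$ has Hausdorff dimension at most $n-\frac{2}{p-1}$ in the parabolic metric. It is empty if this number is negative.
\end{theorem}

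For a reversible network, parabolic regularity then shows that $u$ is smooth off $S$. In particular, every renormalized solution is smooth almost everywhere. Theorem \ref{MAIN} also completes the classification of the orders that guarantee global regularity.

\begin{corollary}
Fix integers $n,p\geq1$. Classical solutions of (\ref{RD}) are global for all conservative reversible networks of order at most $p$, all diffusivities, and all smooth positive data if and only if $p\leq2$ or $(n,p)=(1,3)$.
\end{corollary}

The ``if'' part is the content of \cite{FMT} and \cite{GV,Tg}. Our networks have many species and use catalysts, so we do not decide the question for a single reversible reaction. We also do not claim that the bound in Theorem \ref{PR} is attained.

Several further ideas are borrowed. Prescribing a self-similar solution and then fitting the nonlinearity to it is the method of \cite{PS1}. Imitating a given dynamics in a closed network, by means of catalysts and a supply of fuel, goes back to Korzukhin; see \cite{ET}. Here the imitation has to be exact and reversible, and the fuel itself has to be carried into the singularity. The spatial barrier of \cite{KP,O,C} needs an exceptional set of dimension below one, so we replace it with De Giorgi iteration, which was applied to these systems in \cite{GV}. Switching off a modification of the entropy at large concentrations is adapted from \cite{F2}.

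Section 2 derives Theorem \ref{PR} from two local entropy estimates, which are established in Section 3. Section 4 constructs the network and proves Theorem \ref{MAIN}. Two technical lemmas are deferred to Section 5. The letters $C,c$ denote positive constants that may change from line to line.

\section{Partial Regularity}

\subsection{Covering the Singular Set}

A \emph{renormalized solution} is a nonnegative $u$ with $u_i\in L^\infty(0,T;L^1(\Omega))$ and $\sqrt{u_i}\in L^2(0,T;H^1(\Omega))$ for every $T$, such that
\begin{equation}\label{REN}
\iint\Big(-\Xi\,\partial_t\psi+\psi\sum_{i,j}\partial_i\partial_j\Xi\;d_i\nabla u_i\cdot\nabla u_j+\sum_i\partial_i\Xi\;d_i\nabla u_i\cdot\nabla\psi\Big)=\iint\psi\sum_i\partial_i\Xi\,f_i(u).
\end{equation}
This is required for all $\psi\in C_c^\infty(\overline\Omega\times(0,\infty))$ and all smooth $\Xi=\Xi(u)$ on $[0,\infty)^m$ with compactly supported gradient. Here $\nabla u_i=2\sqrt{u_i}\,\nabla\sqrt{u_i}$. The definition in \cite{F1} also prescribes the initial value, which plays no role below.

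Put $q=1+2/n$ and $|\nabla\sqrt u|^2=\sum_i|\nabla\sqrt{u_i}|^2$. The Gagliardo-Nirenberg inequality on $\Omega$ gives
\begin{equation}\label{GN}
\iint|v|^{2q}\leq C\Big(\esssup_t\int v^2\Big)^{2/n}\iint(|\nabla v|^2+v^2).
\end{equation}
Taking $v=\sqrt{u_i}$ shows that $u\in L^q(\Omega\times(0,T))$ for every $T$.

The following two estimates are proved in Section 3. Let $0<\gamma<2/n$ and $\phi\in C_c^\infty(\overline\Omega\times(0,\infty))$. Then
\begin{equation}\label{EST1}
\esssup_t\int\phi^2H(u)\leq C\iint(|\phi\,\partial_t\phi|+|\nabla\phi|^2)(1+|u|^{1+\gamma}).
\end{equation}
Moreover, if $\Lambda$ is sufficiently large, $\Lambda\leq k<k'\leq2\Lambda$, and $M=\Lambda\log^3\Lambda$, then for each $i$
\begin{multline}\label{EST2}
\esssup_t\int\phi^2(u_i-k')_++\iint_{\{u_i>k'\}}\phi^2|\nabla\sqrt{u_i}|^2\\
\leq C\iint_{\{|u|\geq k\}}(|\phi\,\partial_t\phi|+|\nabla\phi|^2+M^{p-1}\phi^2)\,|u|^{1+\gamma}.
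\end{multline}
The constants may depend on $\gamma$ but not on $\phi,\Lambda,k,k'$. The essential feature of (\ref{EST2}) is that $|u|^p$, which need not be integrable, does not appear.

Fix $T>0$ and $0<b<2/(p-1)$. A \emph{cube at level $j$} is a cell of the space-time grid with spatial side $2^{-j}$ and duration $4^{-j}$ that meets $\overline\Omega\times[0,T]$. Let $Q^*$ be the union of the cell $Q$ and its neighbors, intersected with $\Omega\times(0,\infty)$. We call $Q$ \textbf{bad} if
$$\iint_{Q^*}|\nabla\sqrt u|^2\geq2^{-j(n-b)}.$$
Let $E$ be the set of points that lie in bad cubes of infinitely many levels.

\begin{proposition}\label{COVER}
If $b\leq n$, then $E$ has parabolic Hausdorff dimension at most $n-b$. If $b>n$, then $E$ is empty.
\end{proposition}
\begin{proof}
The sets $Q^*$ of one level have bounded overlap, and $|\nabla\sqrt u|^2$ is integrable on $\Omega\times(0,T+2)$. So there are at most $C2^{j(n-b)}$ bad cubes at level $j\geq0$. If $b>n$, there are none for large $j$. Otherwise, for any $J$ the bad cubes of levels $j\geq J$ cover $E$, and $\sum_{j\geq J}2^{j(n-b)}2^{-js}\to0$ as $J\to\infty$ whenever $s>n-b$.
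\end{proof}

\subsection{Subcritical Growth Away from Bad Cubes}

Fix $(x_0,t_0)\in(\overline\Omega\times(0,T))\setminus E$. Write $\Omega_r=\Omega\cap B_r(x_0)$ and $Q_r=\Omega_r\times(t_0-r^2,t_0+r^2)$. All radii below are small, depending on this point. Thus $|\Omega_r|$ is comparable to $r^n$, the Poincar\'e inequality holds on $\Omega_r$ with constant $Cr$, and
\begin{equation}\label{GOOD}
\iint_{Q_r}|\nabla\sqrt u|^2\leq Cr^{n-b}.
\end{equation}
Let $\mu(r)=1+r^{-n-2}\iint_{Q_r}|u|$. H\"older's inequality between $L^1$ and $L^q$ gives
\begin{equation}\label{INTERP}
r^{-n-2}\iint_{Q_r}|u|^{1+\gamma}\leq\mu(r)^{1-\gamma n/2}(Cr^{-n-2})^{\gamma n/2}\leq Cr^{-\gamma'}\mu(r),\qquad\gamma'=\frac{\gamma n(n+2)}{2}.
\end{equation}

\begin{proposition}\label{GROWTH}
For every $b'>b$ we have $\mu(r)\leq r^{-b'}$ for all sufficiently small $r$.
\end{proposition}
\begin{proof}
Since $|u|\leq C(1+H(u))$, Equations (\ref{EST1}) and (\ref{INTERP}) show that the mean of $|u(t)|$ over $\Omega_{r/2}$ is at most $Cr^{-\gamma'}\mu(r)$ for almost every $t$ with $|t-t_0|<r^2/4$. Split $\sqrt{u_i}$ into its mean over $\Omega_{r/2}$ and a remainder. The Poincar\'e inequality and (\ref{GOOD}) give, for $\rho\leq r/2$,
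$$\mu(\rho)\leq Cr^{-\gamma'}\mu(r)+C(r/\rho)^{n+2}r^{-b}.$$
Let $b_*=\limsup_{r\to0}\log\mu(r)/\log(1/r)$. It lies in $[0,n]$ because $u\in L^\infty_tL^1_x$. Taking $\rho=r^{1+\epsilon}$ and then letting $\gamma\to0$, we find
$$(1+\epsilon)b_*\leq\max\{b_*,\ b+\epsilon(n+2)\}$$
for every $\epsilon>0$. If $b_*>0$, the maximum must be its second entry, and $\epsilon\to0$ gives $b_*\leq b$.
\end{proof}

\subsection{Regularity Away from Bad Cubes}

\begin{proposition}\label{REG}
The solution $u$ is essentially bounded near $(x_0,t_0)$.
\end{proposition}
\begin{proof}
Choose $b<b'<b''<2/(p-1)$ and set $\Lambda=r^{-b''}$. For small $r$ we have $M^{p-1}\leq r^{-2}$. Define
$$k_j=(2-2^{-j})\Lambda,\qquad r_j=\tfrac r2(1+2^{-j}),\qquad Y_j=r^{-n-2}\iint_{Q_{r_j}\cap\{|u|\geq k_j\}}(|u|/\Lambda)^{1+\gamma}.$$
Let $\phi$ be a standard cutoff between $Q_{r_{j+1}}$ and $Q_{r_j}$. Take $k=k_j$ and $k'=(k_j+k_{j+1})/2$, and put $v_i=\phi\,(\sqrt{u_i}-\sqrt{k'})_+$. Since $v_i^2\leq\phi^2(u_i-k')_+$, Equation (\ref{EST2}) yields
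$$\esssup_t\int v_i^2+\iint|\nabla v_i|^2\leq C4^jr^n\Lambda^{1+\gamma}Y_j.$$
On $Q_{r_{j+1}}\cap\{|u|\geq k_{j+1}\}$ we have $\max_iv_i^2\geq c4^{-j}|u|$ and $(|u|/\Lambda)^{1+\gamma}\leq(|u|/\Lambda)^q$. Using (\ref{GN}) and $nq=n+2$, we obtain
$$Y_{j+1}\leq C16^{jq}\Lambda^{\gamma q}Y_j^q.$$
By induction, $Y_j\leq16^{-jq/(q-1)}Y_0$ for all $j$ provided that $Y_0\leq c\Lambda^{-\gamma q/(q-1)}$. Equation (\ref{INTERP}) and Proposition \ref{GROWTH} give $Y_0\leq Cr^{b''-b'-\gamma'}$. The required inequality therefore holds if we choose first $\gamma$ and then $r$ small. Hence $Y_j\to0$, which means that $|u|\leq2\Lambda$ almost everywhere on $Q_{r/2}$.
\end{proof}

We have shown that $S\cap\{t<T\}\subset E$. Since $T$ is arbitrary and $b$ may be taken arbitrarily close to $2/(p-1)$, Theorem \ref{PR} follows from Proposition \ref{COVER}.

\section{Estimates for the Local Entropy}

\subsection{The Truncated Entropy}

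We need a function that vanishes below the level $k$ but equals $H$ as soon as \emph{one} concentration is very large, so that (\ref{ENT}) applies there. Take $\Lambda$ so large that $M\geq2\Lambda$ and $h_i'\geq1$ on $[\Lambda,\infty)$. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $[0,k]$ and to $1$ on $[k',\infty)$. Fix a smooth nonincreasing $\chi_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$g_i(s)=\int_0^s\vartheta h_i',\qquad e(u)=\sum_i(h_i-g_i)(u_i),\qquad\chi(u)=\Big(1-\prod_j\chi_0(u_j/M)\Big)^2,$$
$$\Psi(u)=\sum_ig_i(u_i)+\chi(u)e(u),\qquad\omega_i(u)=\chi(u)+(1-\chi(u))\vartheta(u_i).$$
Since $0\leq g_i\leq h_i$, we have $(u_i-k')_+\leq\Psi\leq H\mathbf 1_{\{|u|\geq k\}}$. Since $h_i-g_i$ is constant on $[k',\infty)$, we also have
\begin{equation}\label{EB}
|e|\leq C\Lambda\log\Lambda,\qquad\sqrt{u_i}\,|\partial_ie|\leq C\sqrt\Lambda\log\Lambda.
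\end{equation}
Finally, $|\partial_j\chi|\leq C\sqrt\chi/M$ and $|\partial_i\partial_j\chi|\leq C/M^2$. Any derivative of $\chi$ involving the index $j$ vanishes unless $M\leq u_j\leq2M$, and there $\omega_j=1$.

\subsection{Estimate for the Diffusion Term}

\begin{lemma}\label{DIFF}
For $\Lambda$ large, $u\in(0,\infty)^m$, and $z_1,\dots,z_m\in\mathbb{R}^n$, we have
$$\sum_{i,j}\partial_i\partial_j\Psi\;d_iz_i\cdot z_j\geq c\sum_i\omega_i\frac{|z_i|^2}{u_i},\qquad u_i|\partial_i\Psi|^2\leq C\omega_i|u|^{1+\gamma}\mathbf 1_{\{|u|\geq k\}}.$$
\end{lemma}
\begin{proof}
Differentiation gives $\partial_i\Psi=\omega_ih_i'+e\,\partial_i\chi$ and
$$\partial_i\partial_j\Psi=\delta_{ij}\Big(\frac{\omega_i}{u_i}+(1-\chi)\vartheta'h_i'\Big)+R_{ij},\qquad R_{ij}=\partial_ie\,\partial_j\chi+\partial_je\,\partial_i\chi+e\,\partial_i\partial_j\chi.$$
Here $\vartheta'h_i'\geq0$. From (\ref{EB}), the properties of $\chi$, and $\chi\leq\omega_i$, we get
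$$\sqrt{u_iu_j}\,|R_{ij}|\leq C\Big(\sqrt{\frac\Lambda M}\log\Lambda+\frac\Lambda M\log\Lambda\Big)\sqrt{\omega_i\omega_j}\leq\frac{C\sqrt{\omega_i\omega_j}}{\sqrt{\log\Lambda}}.$$
The first inequality follows for large $\Lambda$. For the second, note that $\partial_i\Psi=0$ if $|u|<k$. If $|u|\geq k$, then $\sqrt{u_i}\,|h_i'(u_i)|\leq C\sqrt{|u|}\log|u|$ and $\sqrt{u_i}\,|e\,\partial_i\chi|\leq C\omega_i\sqrt{|u|}$.
\end{proof}

\subsection{Estimate for the Reaction Term}

\begin{lemma}\label{REAC}
On $(0,\infty)^m$ we have $\sum_i\partial_i\Psi\,f_i\leq CM^{p-1}|u|^{1+\gamma}\mathbf 1_{\{|u|\geq k\}}$.
\end{lemma}
\begin{proof}
The left side equals
$$\chi\sum_ih_i'f_i+\sum_i\big((1-\chi)\vartheta(u_i)h_i'+e\,\partial_i\chi\big)f_i.$$
The first term is nonpositive by (\ref{ENT}). The second vanishes unless $k\leq|u|\leq2M$, and there it is at most $C|u|^p\log|u|\leq CM^{p-1}|u|^{1+\gamma}$.
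\end{proof}

\begin{proof}[Proof of (\ref{EST1}) and (\ref{EST2})]
For (\ref{EST2}), put $W(u)=|u|^{1+\gamma}\mathbf 1_{\{|u|\geq k\}}$ and $\kappa=M^{p-1}$. For (\ref{EST1}), take instead $\Psi=H$, $\omega_i=1$, $W=1+|u|^{1+\gamma}$, and $\kappa=0$. In both cases the first inequality of Lemma \ref{DIFF} holds, and
$$0\leq\Psi\leq CW,\qquad u_i|\partial_i\Psi|^2\leq C\omega_iW,\qquad\sum_i\partial_i\Psi\,f_i\leq C\kappa W.$$
Define $\Gamma_L$ by $\Gamma_L(0)=0$ and $\Gamma_L'(y)=\chi_0(L^{-1}\log(2+y))$. Write $\tilde u_i=u_i+\epsilon$ with $0<\epsilon<1/2$. The function $\Xi(u)=\Gamma_L(\Psi(\tilde u))$ is allowed in (\ref{REN}). We take $\psi$ to be $\phi^2$ times an approximation of the indicator of $(0,t)$. Two error terms arise.

The first contains $\Gamma_L''$. For large $L$ it is supported where $|\tilde u|\geq R_L$, for some $R_L\to\infty$. There $\Psi=H$ is comparable to $|\tilde u|\log|\tilde u|$, so
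$$|\Gamma_L''(\Psi)|\leq\frac{C}{|\tilde u|\log^2|\tilde u|},\qquad\tilde u_i|\partial_i\Psi|^2\leq C|\tilde u|\log^2|\tilde u|.$$
This error is therefore at most $C\iint_{\{|\tilde u|\geq R_L\}}\phi^2|\nabla\sqrt u|^2$. It tends to zero as $L\to\infty$, uniformly in $\epsilon$.

The second comes from replacing $f(u)$ with $f(\tilde u)$. As $f$ is locally Lipschitz, it is $O(\epsilon|\log\epsilon|)$ for fixed $L$ and $\phi$.

Applying Young's inequality to the term with $\nabla\psi$, we obtain for almost every $t$, up to these two errors,
$$\int\phi^2\Xi(u(t))+c\int_0^t\!\!\int\phi^2\,\Gamma_L'\sum_i\omega_i(\tilde u)|\nabla\sqrt{\tilde u_i}|^2\leq C\iint(|\phi\,\partial_t\phi|+|\nabla\phi|^2+\kappa\phi^2)W(\tilde u).$$
Let $\epsilon\to0$ and then $L\to\infty$. On the left we use Fatou's lemma. On the right we use that $W$ is upper semicontinuous and that $W(\tilde u)\leq C(1+|u|^q)$. Since $\omega_i=1$ where $u_i>k'$, both estimates follow.
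\end{proof}

\section{Blowup}

In this section $n$ and $p$ are as in Theorem \ref{MAIN}, and $a=1/(p-1)$. Thus $ap=a+1$, and either $n\geq2$ and $a\leq1/2$, or $n=1$ and $a\leq1/3$.

\subsection{The Prescribed Cascade}

On functions of $t$ and $s=|x|^2$, the Laplacian acts as $\Delta_s=4s\partial_s^2+2n\partial_s$. We work on the whole punctured $(t,s)$-plane, including the unphysical half $s<0$, and write
$$t=\sigma\cos\theta,\qquad s=\sigma\sin\theta.$$
Every concentration will have the form $\sigma^{-a}U(\theta)$ with $U$ a real trigonometric polynomial, which we call its \emph{profile}. Let $\mathcal T_K$ be the space of such polynomials of degree at most $K$. Define $L_d$ by
$$(\partial_t-d\Delta_s)(\sigma^{-a}U)=\sigma^{-a-1}L_dU.$$
Each of $\partial_t$, $\partial_s$, and multiplication by $s$ shifts angular frequencies by $\pm1$. Therefore
\begin{equation}\label{SHIFT}
L_de^{ik\theta}\text{ contains only frequencies in }[k-3,k+3].
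\end{equation}

The first lemma will provide a mass-conserving motion that concentrates at the origin.

\begin{lemma}\label{POT}
There is a function $\Phi$, equal to $\sigma^{1-a}$ times a trigonometric polynomial, with $\partial_t\Phi>0$ and $\Delta_s\Phi>0$ everywhere. It can be chosen so that $\varrho=\partial_t\Phi/\Delta_s\Phi$ satisfies $\max\varrho<(1+K_n/p)\min\varrho$, where $K_n$ depends only on $n$.
\end{lemma}
\begin{proof}
For $0<\lambda\leq1$ let $\sigma_\lambda=(s^2+\lambda^2t^2)^{1/2}$, so that $\lambda\sigma\leq\sigma_\lambda\leq\sigma$. With $y=s^2/\sigma_\lambda^2\in[0,1]$, differentiation gives, for any real $b$,
\begin{equation}\label{QB}
\Delta_s(s\sigma_\lambda^{-b})=\sigma_\lambda^{-b}q_b(y),\qquad q_b(y)=2n-(2n+12)by+4b(b+2)y^2.
\end{equation}
For $(n,a)=(2,\frac12)$ we get $q_a=4-8y+5y^2$. For $(n,a)=(1,\frac13)$ we get $q_a=2-\frac{14}3y+\frac{28}9y^2$. Both have negative discriminant. For $y\in[0,1]$ and $0<a\leq\frac12$, the value $q_a(y)$ is increasing in $n$ and nonincreasing in $a$. Hence $q_a\geq c>0$ on $[0,1]$ in all our cases.

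Now let $\Phi=s\sigma_\lambda^{-a}+\delta\,t\sigma^{-a}$. We have $|\partial_t(s\sigma_\lambda^{-a})|\leq\lambda\sigma_\lambda^{-a}\leq\lambda^{1-a}\sigma^{-a}$, and so
$$\Delta_s\Phi\geq(c-C\delta)\sigma^{-a},\qquad\partial_t\Phi\geq\big((1-a)\delta-\lambda^{1-a}\big)\sigma^{-a},$$
with $c,C$ independent of $\lambda$. Both are positive if we choose first $\delta$ and then $\lambda$ small. Approximating $\sigma^{a-1}\Phi$ in $C^2$ of the circle by a trigonometric polynomial preserves the two strict inequalities.

For $p$ large in terms of $n$, we use instead $\Phi=(s+2nt)\sigma^{-a}$. Then $\partial_t\Phi$ and $\Delta_s\Phi$ are both $(2n+O(a))\sigma^{-a}$, so $\varrho=1+O(1/p)$. The finitely many remaining values of $p$ are covered by enlarging $K_n$.
\end{proof}

A dilation of $x$ multiplies $d_1$ and $d_2$ by a common factor. In proving the first part of Theorem \ref{MAIN} we may therefore assume $d_1<\varrho<d_2$. We now split the moving mass into fuel and waste, each with a slow and a fast form, in such a way that fuel is consumed everywhere.

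\begin{proposition}\label{FUEL}
There are positive trigonometric polynomials $F_1,F_2,W_1,W_2$ and a constant $\kappa>0$ such that
$$L_{d_1}F_1+L_{d_2}F_2=-\kappa,\qquad L_{d_1}W_1+L_{d_2}W_2=\kappa.$$
\end{proposition}
\begin{proof}
The functions $V_1=(d_2\Delta_s-\partial_t)\Phi$ and $V_2=(\partial_t-d_1\Delta_s)\Phi$ are positive. Since $\partial_t$ and $\Delta_s$ commute, $\sum_i(\partial_t-d_i\Delta_s)V_i=0$.

Let $b=a+1$ and $y=s^2/\sigma^2$, and set
$$G_0=t\sigma^{-b}(4a-4-2n+4by),\qquad G_1=s\sigma^{-b}.$$
We compute
$$\partial_t(t\sigma^{-b})=\sigma^{-b}(by-a),\qquad\partial_t(t\sigma^{-b}y)=\sigma^{-b}\big((b+2)y^2-(b+1)y\big).$$
Together with (\ref{QB}), this gives
$$\partial_tG_0-\Delta_sG_1=-(1-a)(2n-4a)\,\sigma^{-a-1}.$$
Define $Z_1,Z_2$ by $Z_1+Z_2=G_0$ and $d_1Z_1+d_2Z_2=G_1$. Let $F_i$ and $W_i$ be the profiles of $V_i+\delta Z_i$ and $V_i-\delta Z_i$. They are positive for small $\delta>0$, and the identities hold with $\kappa=\delta(1-a)(2n-4a)>0$.
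\end{proof}

\subsection{Catalysts and Gates}

The reaction rates must depend on $\theta$ in a prescribed way. We arrange this with catalysts. The catalysts diffuse too, so they must in turn be maintained by catalyzed reactions. The next lemma, proved in Section 5.1, allows this process to close with finitely many species. We call
$$X_{k,l}=1+\tfrac12\cos(k\theta-l\pi/3),\qquad1\leq k\leq K,\quad l\in\mathbb{Z}/6\mathbb{Z},$$
the \emph{harmonics}. Note that their sum is the constant $6K$.

\begin{lemma}\label{CAT}
Let $\mathcal G$ be a finite set of positive trigonometric polynomials. There exist $K\geq3$ with $\mathcal G\subset\mathcal T_{K-2}$ and a finite family $\mathcal X$, consisting of the harmonics and of some positive elements of $\mathcal T_{K-2}$, with the following property. Let $\mathcal K\subset\mathcal T_{2K}$ be the convex cone generated by the products $XX'$ with $X,X'\in\mathcal X$. Then the interior of $\mathcal K$ in $\mathcal T_{2K}$ contains $\{1\}\cup\mathcal X\cup\mathcal G$.
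\end{lemma}

We apply it with $\mathcal G=\{F_1,F_2,W_1,W_2\}$. Let $N$ be a large integer and let $\eta,\epsilon\in(0,1)$ be small. Each species $X$ is assigned a profile $U_X$, an amplitude $\eta_X$, a diffusivity $d_X$, and an energy $E_X$:
\begin{center}
\begin{tabular}{l|c|c|c|c}
species&$U_X$&$\eta_X$&$d_X$&$E_X$\\\hline
fuel, $i=1,2$&$F_i$&$1$&$d_i$&$3N$\\
waste, $i=1,2$&$\widetilde W_i$&$1$&$d_i$&$0$\\
one catalyst for each $X\in\mathcal X$&$X$&$\eta$&$d_1$&$0$\\
rungs $A_j$, $0\leq j\leq N$&$1$&$\eta$&$d_1$&$3j-1$\\
sources $B_h$, $h\in\{0,N\}$&$1$&$\eta$&$d_1$&$3h+1$
\end{tabular}
\end{center}
Here
$$\widetilde W_1=W_1-\eta\Big(N+3+\sum_{X\in\mathcal X}X\Big),\qquad\widetilde W_2=W_2.$$
The profile $\widetilde W_1$ belongs to $\mathcal T_{K-2}$ and is positive for small $\eta$. By Proposition \ref{FUEL},
\begin{equation}\label{TOTAL}
\sum_{\text{all species}}\eta_XL_{d_X}U_X=0.
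\end{equation}
The intended solution and the equilibrium state are
$$u^\sharp_X=\eta_X\sigma^{-a}U_X,\qquad\bar u_X=\eta_X\epsilon^{E_X}.$$

All our reactions will have exactly $p$ molecules on each side. Since $ap=a+1$, the rate in (\ref{MA}) of such a reaction $\alpha\rightleftharpoons\beta$, evaluated at $u^\sharp$, is $\sigma^{-a-1}$ times
\begin{equation}\label{FLUX}
\tilde k\,\big(U^\alpha-\epsilon^{E\cdot(\alpha-\beta)}U^\beta\big),
\end{equation}
where $\tilde k>0$ is at our disposal. We call (\ref{FLUX}) the \emph{flux} of the reaction. The function $u^\sharp$ solves the system precisely when the net flux into each species $X$ equals $\eta_XL_{d_X}U_X$. We use two kinds of gates.

A \textbf{valve} from $Y$ to $Y'$ is a collection of reactions
$$Y+X+X'+(p-3)A_0\rightleftharpoons Y'+X+X'+(p-3)A_0,$$
where $X,X'$ are catalysts. Given any $P\in\mathcal K$, called the \emph{control}, we can choose the reactions and their rate constants so that the total flux from $Y$ to $Y'$ is
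$$P\,\big(U_Y-\epsilon^{E_Y-E_{Y'}}U_{Y'}\big).$$
In particular, if $U_Y=U_{Y'}=1$ and $E_Y>E_{Y'}$, the flux can be any element of $\mathcal K$.

A \textbf{pump} is a reaction
$$A_j+A_h+(p-2)A_0\rightleftharpoons A_{j-1}+B_h+(p-2)A_0,\qquad1\leq j\leq N,\quad h\in\{0,N\}.$$
It transfers one molecule from $A_j$ to $A_{j-1}$ and one from $A_h$ to $B_h$. All the profiles involved equal $1$, and the energy drops by $3-2=1$. So its flux can be any positive constant.

\subsection{The Network}

Each fuel, waste, or catalyst species will be filled from a source and drained into a rung. The spent fuel descends the ladder $A_N,\dots,A_0$ and drives the pumps that refill the sources. A long ladder lets each molecule of fuel drive as many pumps as we need.

\begin{proposition}\label{NET}
For suitable $N,\eta,\epsilon$, there is a network of valves and pumps for which $(\partial_t-d_X\Delta_s)u_X^\sharp=f_X(u^\sharp)$ for every species $X$.
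\end{proposition}
\begin{proof}
Let $\mathcal S_N$ consist of the two fuels, and let $\mathcal S_0$ consist of the two wastes and the catalysts. The species in $\mathcal S_h$ have energy $3h$.

\emph{Step 1: the species in $\mathcal S_0\cup\mathcal S_N$.} Put $R_X=L_{d_X}U_X+\Theta U_X$, where $\Theta$ is a large constant. By (\ref{SHIFT}), $R_X\in\mathcal T_{2K}$. For $X\in\mathcal S_h$, install a valve from $B_h$ to $X$ with control $P_X$ and a valve from $X$ to $A_h$ with control $P'_X$, where
\begin{equation}\label{CONTROL}
P_X=\eta_X\frac{R_X-\epsilon\Theta}{1-\epsilon^2},\qquad P'_X=\eta_X\frac{\Theta-\epsilon R_X}{1-\epsilon^2}.
\end{equation}
Step 3 verifies that these and all later controls lie in $\mathcal K$. Both valves lower the energy by $1$. The net flux into $X$ is therefore
$$P_X(1-\epsilon U_X)-P'_X(U_X-\epsilon)=(P_X+\epsilon P_X')-(P_X'+\epsilon P_X)U_X=\eta_X(R_X-\Theta U_X),$$
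which equals $\eta_XL_{d_X}U_X$, as required.

The total flux that these valves draw from $B_h$ is
$$J_h=\sum_{X\in\mathcal S_h}P_X(1-\epsilon U_X).$$
We claim that $J_h\in\mathcal T_{2K}$. A species with profile in $\mathcal T_{K-2}$ contributes a term of degree at most $2K-1$. For the harmonics, fix $k$ and expand the summand in powers of $e^{\pm il\pi/3}$. Only exponents between $-2$ and $2$ occur, and summation over $l$ removes all but the exponent zero. What remains is a combination of $1$, $L_{d_1}1$, and $e^{\mp ik\theta}L_{d_1}e^{\pm ik\theta}$. By (\ref{SHIFT}) it has degree at most $3$. This proves the claim.

\emph{Step 2: the sources and rungs.} Put $\ell=L_{d_1}1\in\mathcal T_3$. Each source and rung requires the net flux $\eta\ell$. Let $\Pi$ be a large constant, and set $\lambda_j=\kappa-(N-j+2)\eta\ell$. Install:
\begin{itemize}
\item all $2N$ pumps, each with flux $\Pi/N$;
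\item for $h\in\{0,N\}$, a valve from $B_h$ to $A_h$ with flux $\Pi-J_h-\eta\ell$;
\item for $1\leq j\leq N$, a valve from $A_j$ to $A_{j-1}$ with flux $\lambda_j-2\Pi/N$.
\end{itemize}
The pumps transfer a total of $\Pi$ from $A_h$ to $B_h$. The pumps and the last set of valves together transfer $\lambda_j$ from $A_j$ to $A_{j-1}$.

The net flux into $B_h$ is thus $\Pi-J_h-(\Pi-J_h-\eta\ell)=\eta\ell$. For $0<j<N$, the net flux into $A_j$ is $\lambda_{j+1}-\lambda_j=\eta\ell$. By Proposition \ref{FUEL}, the fuels drain $J_N+\kappa$ into $A_N$, so the net flux into $A_N$ is
$$(J_N+\kappa)+(\Pi-J_N-\eta\ell)-\Pi-\lambda_N=\eta\ell.$$
Every species other than $A_0$ now has the correct net flux. So does $A_0$, by (\ref{TOTAL}) and the fact that every reaction conserves the number of molecules.

\emph{Step 3: the choice of constants.} Let $R_X^0$ denote $R_X$ with $W_1$ in place of $\widetilde W_1$. By Lemma \ref{CAT}, the profiles $F_i$, $W_i$, and $X\in\mathcal X$ are interior points of $\mathcal K$. We may therefore fix $\Theta$ so large that every $R_X^0$ is interior.

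Let $J_h^0$ be the sum of $R_X^0$ over the two species of amplitude $1$ in $\mathcal S_h$. It does not depend on $N$. Since $1$ is interior, we may fix $\Pi>0$ so that $\Pi-J_h^0$ is interior for both values of $h$. Then we fix $N>2\Pi/\kappa$.

As $(\eta,\epsilon)\to(0,0)$, we have in $\mathcal T_{2K}$
$$\frac{P_X}{\eta_X}\to R_X^0,\qquad\frac{P_X'}{\eta_X}\to\Theta,\qquad\Pi-J_h-\eta\ell\to\Pi-J_h^0,\qquad\lambda_j-\frac{2\Pi}N\to\kappa-\frac{2\Pi}N.$$
All four limits are interior points of $\mathcal K$. Hence all the valves exist when $\eta$ and $\epsilon$ are small and positive.
\end{proof}

The network just constructed has the form (\ref{MA}), is conservative, and has order $p$. Setting $s=|x|^2$ gives $\sigma=(t^2+|x|^4)^{1/2}$, and the first part of Theorem \ref{MAIN} follows.

\subsection{Blowup in a Bounded Domain}

We now regard $u^\sharp$ as a function of $(x,t)$ and transplant it to $\Omega$. The argument is a gluing construction of the usual stable manifold type. The map $f$ is a homogeneous polynomial of degree $p$ on $\mathbb{R}^m$. Put $D=\operatorname{diag}(d_X)$ and $V=f'(u^\sharp)$, so that
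\begin{equation}\label{VB}
V(\lambda x,\lambda^2t)=\lambda^{-2}V(x,t),\qquad|V(x,t)|\leq C(|t|+|x|^2)^{-1}.
\end{equation}
Let $C_0$ be the space of continuous maps $\mathbb{R}^n\to\mathbb{R}^m$ that vanish at infinity. The following lemma is proved in Section 5.2.

\begin{lemma}\label{LIN}
There are $\nu\in(0,\frac1{4p})$, a finite-dimensional subspace $\mathcal Z\subset C_0$, and a constant $C$ with the following property. For every $T>0$ there is a linear map that assigns to each $g\in C([-T,0);C_0)$ for which the right side below is finite a mild solution $v$ of $(\partial_t-D\Delta-V)v=g$ on $\mathbb{R}^n\times[-T,0)$, such that $v(\sqrt T\,\cdot,-T)\in\mathcal Z$ and
$$\|v\|_T:=\sup\,(|t|/T)^\nu\big(|v|+|t|^{1/2}|\nabla v|\big)\leq C\sup\,|t|\,(|t|/T)^\nu|g|.$$
\end{lemma}

\begin{proof}[Proof of the second part of Theorem \ref{MAIN}]
Assume that $x_0=0$ and $B_{3\rho}\subset\Omega$. We work on the time interval $[-T,0)$ with $T\leq1$ small. Let $\zeta\in C_c^\infty(B_{2\rho})$ equal $1$ on $B_\rho$, and let $\chi\in C_c^\infty(B_{3\rho})$ equal $1$ on $B_{2\rho}$. We look for a solution
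$$u=\chi(u^\sharp+v)+w,$$
with $v$ defined on $\mathbb{R}^n$ and $w$ on $\overline\Omega$. Since $\chi\zeta=\zeta$, it suffices to solve
\begin{align*}
(\partial_t-D\Delta-V)v&=g:=\zeta\big[f(u^\sharp+v+w)-f(u^\sharp)-Vv\big],\\
(\partial_t-D\Delta)w&=\tilde g:=(1-\zeta)\big[f(u)-\chi(f(u^\sharp)+Vv)\big]+D(2\nabla\chi\cdot\nabla+(\Delta\chi))(u^\sharp+v).
\end{align*}
We invert the first equation by Lemma \ref{LIN}. We invert the second by Duhamel's formula for the Neumann heat semigroup, with $w(-T)=(1,\dots,1)$. This defines a map $(v,w)\mapsto(\hat v,\hat w)$. We consider it on the set of continuous pairs with $\|v\|_T\leq R$ and $\|w\|_\infty\leq2$, where $R$ is chosen below.

On this set $|v+w|\leq(R+2)(T/|t|)^\nu$. Since $\nu<a$, this is at most $|t|^{-a}$ for small $T$. Using $a(p-2)=1-a$, we find
$$|f'(u^\sharp+v+w)-V|\leq C|t|^{a-1}|v+w|\leq C_RT^a|t|^{-1}.$$
Write $\delta$ for the difference between quantities belonging to two pairs. Lemma \ref{LIN} and (\ref{VB}) give
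$$\|\delta\hat v\|_T\leq C_1\|\delta w\|_\infty+C_RT^a\big(\|\delta v\|_T+\|\delta w\|_\infty\big),$$
with $C_1$ independent of $R$ and $T$. Also $\hat v=0$ when $(v,w)=(0,0)$.

The function $\tilde g$ vanishes on $B_\rho$, and outside this ball $u^\sharp$, $\nabla u^\sharp$, and $V$ are bounded. Since $p\nu<1/4$, both $\tilde g$ and its Lipschitz constant with respect to $(v,w)$ are at most $C_R|t|^{-3/4}$. Hence
$$\|\hat w-(1,\dots,1)\|_\infty\leq C_RT^{1/4},\qquad\|\delta\hat w\|_\infty\leq C_RT^{1/4}\big(\|\delta v\|_T+\|\delta w\|_\infty\big).$$
Take $R=3C_1$. For small $T$ the map preserves our set and is a contraction for the norm $\|v\|_T+2C_1\|w\|_\infty$. Its fixed point gives a continuous weak solution $u$ of the Neumann problem on $\overline\Omega\times[-T,0)$. By parabolic regularity, $u$ is smooth for $t>-T$.

Next we check positivity. The function $v(\sqrt T\,\cdot,-T)$ lies in the closed ball of radius $R$ in $\mathcal Z$, which is compact in $C_0$. So there is $R_0$, independent of $T$, with $|v(x,-T)|\leq1/2$ for $|x|\geq R_0\sqrt T$. For $|x|\leq R_0\sqrt T$ and $T$ small, every component of $u^\sharp(x,-T)$ is at least $cT^{-a}\geq R$. Thus every component of $u(-T)$ is at least $1/2$. Each monomial of $f_i$ with a negative coefficient contains the factor $u_i$, so the maximum principle keeps $u$ positive.

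At the origin, $u(0,t)=u^\sharp(0,t)+O(|t|^{-\nu})$, and so each component is comparable to $|t|^{-a}$. For any $r>0$ we have $|Vv+g|+|v|+|\nabla v|\leq C_r|t|^{-3/4}$ on $\{|x|\geq r\}$. Multiplying $v$ by a cutoff and applying Duhamel's formula shows that $v$, and hence $u$, is bounded on $\{|x|\geq2r\}$. Taking $u_0=u(\cdot,-T/2)$ and translating time completes the proof.
\end{proof}

\section{Technical Lemmas}

\subsection{A Self-Sustaining Family of Catalysts}

\begin{proof}[Proof of Lemma \ref{CAT}]
For $h=h_0+\sum_{k\geq1}\rho_k\cos(k\theta-\theta_k)$ with $\rho_k\geq0$, let $\|h\|_A=|h_0|+\sum_k\rho_k$. The Cauchy-Schwarz inequality gives $\|h\|_A\leq C\|h\|_{C^1}$.

We first attach to each $g\in\mathcal G$ a chain of approximate square roots. Since $g^{2^{-J}}\to1$ in $C^1$, we can fix $J$ with $\|g^{2^{-J}}-1\|_A<1/3$. Let $g_0=g$. Given $g_j$, choose $0<\delta_j<\min g_j$, and choose a positive trigonometric polynomial $g_{j+1}$ so close to $\sqrt{g_j-\delta_j}$ in $C^1$ that
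\begin{equation}\label{CHAIN}
g_j=g_{j+1}^2+\delta_j+e_j,\qquad\|e_j\|_A<\delta_j/3.
\end{equation}
The square root is continuous on the positive functions in $C^1$. If all the $\delta_j$ and all the approximation errors are small enough, we therefore also have $\|g_J-1\|_A<1/3$.

Choose $K\geq3$ so that $\mathcal T_{K-2}$ contains every $g_j$ and $e_j$ of every chain. Let $\mathcal X$ consist of all the $g_j$ and the harmonics. We check in turn that $1$, the harmonics, and the $g_j$ are interior points of $\mathcal K$.

The harmonics span $\mathcal T_K$, so their products span $\mathcal T_{2K}$. The identity $1=(6K)^{-2}(\sum X_{k,l})^2$ expresses $1$ as a combination of all these products with strictly positive coefficients. Hence $1$ is interior. It follows that the sum of an element of $\mathcal K$ and a positive constant is interior.

For the harmonics we use the identity
$$4X_{k,l}=X_{k,l-1}^2+X_{k,l}^2+X_{k,l+1}^2+\tfrac58.$$
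It holds because $\cos(\psi-\frac\pi3)$, $\cos\psi$, and $\cos(\psi+\frac\pi3)$ have sum $2\cos\psi$, while their squares have sum $3/2$. Thus every harmonic is interior.

A regular hexagon of circumradius $1/2$ contains the concentric disc of radius $1/3$. So for $1\leq k\leq K$ and any $\theta_k$, the function $1+\frac13\cos(k\theta-\theta_k)$ is a convex combination of harmonics and belongs to $\mathcal K$. If $h\in\mathcal T_K$ and $\|h\|_A<\delta/3$, then
$$\delta+h=\sum_k3\rho_k\big(1+\tfrac13\cos(k\theta-\theta_k)\big)+\Big(\delta+h_0-3\sum_k\rho_k\Big)$$
is interior, because the last term is a positive constant. This applies to $g_J=1+(g_J-1)$ and to each $\delta_j+e_j$. Since $g_{j+1}^2\in\mathcal K$, Equation (\ref{CHAIN}) shows that every $g_j$ is interior, including $g_0=g$.
\end{proof}

\subsection{The Linearized Equation}

\begin{proof}[Proof of Lemma \ref{LIN}]
By the scaling in (\ref{VB}) we may take $T=1$. Let $\mathcal U(t,t')$ be the propagator of $\partial_t-D\Delta-V$ on $C_0$, and define
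$$(\mathcal Mh)(y)=\big(\mathcal U(-\tfrac14,-1)h\big)(y/2).$$
Duhamel's formula gives
$$\mathcal U(-\tfrac14,-1)=e^{\frac34D\Delta}+\int_{-1}^{-1/4}e^{(-\frac14-t)D\Delta}\,V(t)\,\mathcal U(t,-1)\,dt.$$
The first term has norm at most $1$. The second maps the unit ball to functions that are uniformly Lipschitz and, by (\ref{VB}), vanish uniformly at infinity. It is therefore compact.

Consequently, the spectrum of $\mathcal M$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity. Choose $\nu\in(0,\frac1{4p})$ so that none of them has modulus $4^\nu$. Then $\mathcal A=4^{-\nu}\mathcal M$ has no spectrum on the unit circle. Let $\pi_-$ and $\pi_+$ be its spectral projections for the inside and the outside of the circle. They are real operators, and $\mathcal Z=\pi_+C_0$ is finite-dimensional.

Normalize $\sup|t|^{1+\nu}|g|=1$. For a solution $v$, put $v_k(y)=4^{-k\nu}v(2^{-k}y,-4^{-k})$. Rescaling the time interval $[-4^{-k},-4^{-k-1}]$ to $[-1,-\frac14]$ and using (\ref{VB}), we obtain
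$$v_{k+1}=\mathcal Av_k+g_k,$$
where $g_k\in C_0$ depends linearly on $g$ and $\|g_k\|_\infty\leq C$. This recursion has the bounded solution
$$v_k=\sum_{0\leq j<k}\mathcal A^{k-1-j}\pi_-g_j-\sum_{j\geq k}(\mathcal A|_{\mathcal Z})^{k-1-j}\pi_+g_j,$$
for which $v_0\in\mathcal Z$. Let $v$ be the solution with initial value $v_0$.

The gradients of the $v_k$ are also uniformly bounded. For $k\geq1$ this is parabolic smoothing. For $k=0$ it holds because $\mathcal Z=\mathcal M\mathcal Z$ is a finite-dimensional space of functions with bounded gradient. Duhamel's formula on each rescaled interval now gives $|v|+|t|^{1/2}|\nabla v|\leq C|t|^{-\nu}$.
\end{proof}

\end{document}
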